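# A Bloch theorem for plane curves of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a normal crossing union of smooth closed $J$-curves in a tame almost complex projective plane. Suppose that $C$ has at least four components, or three components of degree at least 2. We show that non-normal sequences of $J$-discs omitting $C$ accumulate on finitely many explicit $J$-lines, exponentially fast in terms of their area. This extends Saleur's theorem on four $J$-lines and makes it quantitative. For the standard structure we prove a Bloch theorem with only two components, of total degree at least 4. In particular, the logarithmic Green–Griffiths–Lang conjecture holds for the complement of any two smooth transverse plane curves.

## 1. Introduction

Let $J$ be a smooth almost complex structure on $\mathbb P^2=\mathbb P^2(\mathbb C)$, tamed by the Fubini–Study form $\omega$, normalized so that lines have area 1. A *$J$-disc* is a $J$-holomorphic map $\mathbb D\to\mathbb P^2$. An *entire curve* is a nonconstant $J$-holomorphic map $\mathbb C\to\mathbb P^2$. A sequence of $J$-holomorphic maps is *normal* if its derivatives are locally bounded. Brody's lemma [Br, KO] says that if a sequence is not normal near a point, then affine reparametrizations shrinking to that point make a subsequence converge to an entire curve, called a *Brody limit*.

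A *configuration* is a union $C=C_1\cup\dots\cup C_q$ of $q\ge2$ closed connected embedded $J$-curves which meet transversally and have no triple point. We write $d_j=\deg C_j$ and always assume $d=\sum d_j\ge4$. We say that $C$ has the *Bloch property modulo* $\Delta$ if every sequence of $J$-discs omitting $C$, with no locally uniformly convergent subsequence, tends to $\Delta$ uniformly on compact sets. No curve $\Delta$ has this property when $d\le3$, since a general $J$-line through a double point then meets $C$ in at most two points.

A *diagonal* of $C$ is a $J$-line which meets $C$ in exactly two points, both double. There are finitely many diagonals. The classical theorem of Bloch [Bl] has the following almost complex version.

**Theorem 1** (Saleur [S]). *Four $J$-lines in general position have the Bloch property modulo their three diagonals.*

Duval had earlier treated five $J$-lines [D1], and he later proved Cartan's second main theorem for entire curves and $J$-lines [D2]. See [HC] for curves with bounded derivative. All these results concern components of degree 1.

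More is known for the standard structure. With at least three components, entire curves omitting $C$ are algebraically degenerate, by Noguchi, Winkelmann and Yamanoi [NWY]; see [CZ, GW] for the exceptional set. McQuillan [M] has studied the passage from entire curves to discs on quasi-projective surfaces. For two components, the recent results [HWX, XZ] rely on jet differentials and require the pair of curves to be general.

Here are our results. Distances are normalized to be at most 1, and the distance to the empty set is 1.

**Theorem 2.** *Let $J$ be any tame structure. Let $C$ be a configuration with at least four components, or with three components none of which is a $J$-line. Let $\Delta$ be the union of its diagonals. For every $r<1$ there is a constant $K$ such that every $J$-disc omitting $C$ satisfies*
$$\int_{|z|<r}f^*\omega\le K\Big(1+\log\frac1{\operatorname{dist}(f(0),\Delta)}\Big).$$
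*Moreover, $C$ has the Bloch property modulo $\Delta$.*

This contains Theorem 1. The set $\Delta$ is optimal, because each diagonal carries an entire curve omitting $C$. The logarithm is optimal too, as shown by the discs $[1:e^{nz}:e^{-2n}-1]$, which omit $X_0X_1X_2(X_0+X_1+X_2)=0$.

**Theorem 3.** *Let $J$ be the standard structure. Let $A,B$ be any two smooth plane curves meeting transversally, with $\deg A+\deg B\ge4$. Then $A\cup B$ has the Bloch property modulo an algebraic curve $\Delta$.*

**Corollary.** *In both theorems, the complement of the configuration is hyperbolically embedded modulo $\Delta$, and all its entire curves lie in $\Delta$.*

Indeed, the Bloch property bounds $\|df(0)\|$ when $f(0)$ stays away from $\Delta$. For an entire curve $f$, apply this to the discs $f(z_0+nz)$.

By [Ch], a very general pair $A,B$ with $d\ge5$ admits no rational curve whose normalization meets $A\cup B$ in at most two points. The Corollary, with Lemma 1 below, therefore gives hyperbolic embedding of the complement of a very general pair as soon as $d\ge5$.

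One expects the Bloch property modulo a curve for every normal crossing $J$-curve of degree at least 4. We do not prove this. Irreducible curves are not treated. For nonintegrable $J$, neither are two components, nor three components including a line. For the standard structure, Theorems 2 and 3 cover every configuration except a conic with two lines, a case studied in [NWY, CZ].

Both proofs normalize logarithmic distances and pass to subharmonic limits, following Eremenko and Sodin [ES, E]. Such limits are used for $J$-lines in [HC]. We show that a nonzero limit dominates a positive superharmonic function, which carries information back to the centre of the disc. Theorem 3 needs a further ingredient: the pencil spanned by $A$ and $B$, pulled back by the exponential, has only finitely many entire sections omitting $A\cup B$. The reason is that the secant joining two nearby sections approximates a vector field of degree $d-2\ge2$, which Jensen's formula allows only if the sections are exponentially close.

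## 2. Preliminaries

This section recalls standard facts and proves a lemma on the choice of scale used in both proofs. The letters $K,c$ denote positive constants which may change from line to line. We normalize $dd^c\log|z|=\delta_0$.

### 2.1. Positivity of intersections

We use the following facts from [G, AL].

- Two points lie on a unique $J$-line, and two $J$-lines meet once, transversally.
- An entire curve of finite area extends to a $J$-holomorphic sphere of positive degree.
- A limit of $J$-holomorphic maps on a domain, all omitting an embedded closed $J$-curve, either omits that curve or lies in it.

**Lemma 1.** *(a) Brody limits of maps omitting $C$ omit $C$.*

*(b) There is a neighbourhood $W$ of $C$ such that all $J$-discs in $W\setminus C$ satisfy $\|df(0)\|\le K$.*

*Proof.* A limit meeting $C_j$ lies in $C_j$ and omits its $d_j(d-d_j)\ge3$ double points. This contradicts Picard's theorem. If (b) failed, Brody's lemma would produce a limit inside $C$. ∎

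### 2.2. Subharmonic functions

A sequence $v_n$ of subharmonic functions on a domain, locally bounded above, has a subsequence which either tends to $-\infty$ locally uniformly or converges in $L^1_{\rm loc}$ to a subharmonic function $v$. The second case occurs if the sequence is bounded in $L^1_{\rm loc}$. Hartogs' lemma gives $\limsup v_n(z_n)\le v(z)$ when $z_n\to z$ [Hö, §3.2]. An inequality between subharmonic functions which holds almost everywhere holds everywhere. By Hopf's lemma, a positive superharmonic function on $\mathbb D$ is at least $c(1-|z|)$.

We also use the Denjoy–Carleman–Ahlfors estimate [Ha, Ch. 8]. Suppose that three continuous nonnegative subharmonic functions near 0 have disjoint positivity sets, each meeting every small circle $|z|=r$. Then the product of their maxima on that circle is $O(r^{9/2})$.

### 2.3. Choice of a scale

**Lemma 2.** *Let $\Phi_n\ge0$ be integrable functions on $\mathbb D$ with the following property.*

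*(∗) Whenever, along a subsequence, $\rho_n\to\infty$, $\gamma_n\in\operatorname{Aut}\mathbb D$ and $\rho_n^{-1}\Phi_n\circ\gamma_n$ is bounded in $L^1_{\rm loc}$, a further subsequence converges in $L^1_{\rm loc}$, and the limit either vanishes or dominates a positive superharmonic function.*

*Then either $(\Phi_n)$ is bounded in $L^1_{\rm loc}$, or there are $\rho_n\to\infty$ such that a subsequence of $\rho_n^{-1}\Phi_n$ has a nonzero limit in $L^1_{\rm loc}$.*

*Proof.* Let $m_n(z)$ be the integral of $\Phi_n$, for hyperbolic area, over the hyperbolic disc of centre $z$ and radius 1. The number $M_n=\sup(1-|z|^2)^2m_n(z)$ is finite. If $(M_n)$ is bounded we are done.

Otherwise assume $M_n\to\infty$, and choose $z_n\to\xi\in\overline{\mathbb D}$ at which half the supremum is exceeded. Put $\rho_n=m_n(z_n)$ and $\gamma_n(z)=(z+z_n)/(1+\bar z_nz)$. Then
$$\rho_n^{-1}m_n(\gamma_n(z))\le\frac{2|1+\bar z_nz|^4}{(1-|z|^2)^2}.$$
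So (∗) applies. The function $m$ associated with the limit satisfies $m(0)=1$, hence $m(z)\ge c(1-|z|)$ by Hopf's lemma. If $|\xi|=1$, we would also have $m(-t\xi)\le2(1-t)^2$, which is impossible as $t\to1$. Thus $\gamma_n$ converges to an automorphism, and the lemma follows. ∎

## 3. Construction of limit potentials

In this section and the next, $C$ and $\Delta$ are as in Theorem 2.

### 3.1. Area and derivative

**Lemma 3.** *(a) A sequence of $J$-holomorphic maps on a plane domain, omitting $C$ and of bounded area, is normal.*

*(b) For each $\Lambda>0$ there is $K_\Lambda$ such that every $J$-disc omitting $C$ satisfies $\log\|df(0)\|\le\operatorname{Area}(f)/\Lambda+K_\Lambda$.*

*Proof.* (a) A Brody limit would omit $C$ and extend to a sphere. This sphere meets every $C_j$, necessarily at the image of $\infty$, which would be a triple point.

(b) One of the annuli $2^{-k-1}<|z|<2^{-k}$, with $0\le k\le\operatorname{Area}(f)/\Lambda$, has area at most $\Lambda$. After rescaling, it suffices to bound $\|df_n(0)\|$ for any sequence with bounded area on $1/2<|z|<1$. By (a), a subsequence converges on this annulus. Some $C_j$ does not contain the limit, so the limit omits it. Formula (1) below for $C_j$, with Stokes' theorem, bounds the area on $|z|<3/4$. Apply (a) again. ∎

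### 3.2. The potentials

Let $\Gamma$ be a closed embedded $J$-curve of degree $k$. Duval's Poincaré–Lelong formula [D2, §3] provides a function $\lambda_\Gamma\le0$ and a bounded 1-form $\alpha_\Gamma$, both smooth off $\Gamma$. They satisfy $\lambda_\Gamma=\frac1k\log\operatorname{dist}(\cdot,\Gamma)+O(1)$ and
$$dd^c(\lambda_\Gamma\circ f)=\tfrac1k f^*[\Gamma]-f^*\omega+d(f^*\alpha_\Gamma)\tag{1}$$
for each $J$-disc $f$ not contained in $\Gamma$. Here $f^*[\Gamma]\ge0$ counts intersections. Write $\lambda_j=\lambda_{C_j}$. For a $J$-disc omitting $C$ and not contained in $\Delta$, put
$$\Phi_f=-\sum_\Gamma\lambda_\Gamma\circ f,$$
where $\Gamma$ runs over the components of $C$ and the diagonals.

**Lemma 4.** *Suppose that $\rho_n\ge1$ and that $\rho_n^{-1}\Phi_{f_n}$ is bounded in $L^1_{\rm loc}$. Then $f_n$ has area $O(\rho_n)$ on compact sets. If $\rho_n\to\infty$, then on each relatively compact disc,*
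$$\rho_n^{-1}(\lambda_\Gamma-\lambda_1)\circ f_n$$
*is the sum of a subharmonic function, possibly $-\infty$, and a function tending uniformly to 0. The first summand is harmonic when $\Gamma\subset C$.*

*Proof.* Let $\chi$ be a cutoff function. Testing (1) for $C_1$ against $\chi^2$ gives
$$\int\chi^2f_n^*\omega\le K\rho_n+K\Big(\int\chi^2f_n^*\omega\Big)^{1/2},$$
which proves the area bound.

Suppose $\rho_n\to\infty$. By Lemma 3(b), $L_n=2+\sup_{\operatorname{supp}\chi}\|df_n\|$ satisfies $\log L_n=o(\rho_n)$. The logarithmic potential of $d(\chi f_n^*(\alpha_\Gamma-\alpha_{C_1}))$ is bounded in absolute value by
$$K\int_{\operatorname{supp}\chi}\frac{\|df_n(z')\|}{|z-z'|}\le K+K\sqrt{\rho_n\log L_n}=o(\rho_n).$$
To see this, split the integral at $|z-z'|=1/L_n$ and use Cauchy–Schwarz on the outer part. Subtract this potential and apply (1). ∎

Assume now that $\rho_n\to\infty$ in Lemma 4. Fix a finite set of $J$-lines which contains all lines joining two double points, and at least two lines through each double point. After extraction, the functions in Lemma 4 converge locally uniformly to harmonic functions $h_j=u_{C_j}$ when $\Gamma=C_j$.

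For distinct $i,j,k$ the function $\max(\lambda_i,\lambda_j,\lambda_k)$ is bounded. Hence, locally uniformly,
$$-\rho_n^{-1}\lambda_1\circ f_n\longrightarrow u=\max(h_i,h_j,h_k).\tag{2}$$
For each of our lines $\ell$ we obtain a subharmonic limit $u_\ell\le u$. It may be $-\infty$, unless $\ell$ is a diagonal. By (1), $dd^cu=\lim\rho_n^{-1}f_n^*\omega$. Hartogs' lemma gives
$$\limsup\rho_n^{-1}\lambda_\Gamma(f_n(z_n))\le(u_\Gamma-u)(z)\quad\text{if }z_n\to z.\tag{3}$$
Finally, $\rho_n^{-1}\Phi_{f_n}$ tends in $L^1_{\rm loc}$ to $\Phi=\sum(u-u_\Gamma)$, summed over components and diagonals.

## 4. The limit is diagonal

**Proposition 1.** *If $\Phi\ne0$, then $u-u_\Gamma$ dominates a positive superharmonic function for some $\Gamma$ which is a component of $C$ or a diagonal.*

If $u$ is harmonic, all the functions $u-u_\Gamma$ are nonnegative and superharmonic, so one of them is positive. We therefore assume that $u$ is not harmonic.

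### 4.1. Behaviour at the double points

For a double point $p$, put $u_p=u+\lim\rho_n^{-1}\log\operatorname{dist}(f_n,p)$. It equals $\max(u_\ell,u_{\ell'})$ for any two of our lines through $p$, so it is subharmonic. On a domain where $h_i,h_j<u$, a subsequence of $f_n$ tends to a point $p\in C_i\cap C_j$. On that domain, transversality gives
$$u-u_p=\min\big(d_i(u-h_i),\,d_j(u-h_j)\big).\tag{4}$$

**Fact 1.** *Suppose that $u=\max(h,h')$ near $z_0$, where $h,h'$ are harmonic and $h-h'$ vanishes at $z_0$ with nonzero gradient. If $u-u_p=(k+o(1))(h-h')$ as $z\to z_0$ on the side $h>h'$, then $k\le1$.*

*Proof.* Upper semicontinuity and $u_p\le u$ give $u_p(z_0)=u(z_0)$. The mean of $u_p$ on $|z-z_0|=r$ is at most
$$u(z_0)+(1-k)\,|\nabla(h-h')(z_0)|\,r/\pi+o(r).$$
Apply the submean inequality. ∎

**Fact 2.** *There are harmonic functions $h,h'$ with $u=\max(h,h')$ such that, after extraction, each component $\Omega$ of $\{h\ne h'\}$ has an associated double point $p$ with $u_p=\min(h,h')$ on $\Omega$. Components on which $h-h'$ has opposite signs have different double points.*

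*Proof.* Suppose first that $q\ge4$. The function $u$ agrees on open sets with two different harmonic functions $h,h'$. By (2), each of them equals at least $q-2$ of the $h_j$. Thus $q=4$ and, after relabelling, $h=h_1=h_2$ and $h'=h_3=h_4$. Fact 1 and (4), applied on both sides of a regular arc of $\{h=h'\}$, give $\min(d_1,d_2)=\min(d_3,d_4)=1$. The assertion now follows from (4).

Suppose that $q=3$. Off the set $\{h_1=h_2=h_3\}$ the maps $f_n$ tend to $C$, so $u$ is harmonic there by Lemma 1(b). This analytic set cannot be discrete, so it contains an arc. Shorten the arc so that each nonzero difference $h_i-h_j$ has nonzero gradient on it. Relabel so that $h_2$ lies between $h_1$ and $h_3$ nearby.

At a point of the arc, let $\theta\in[0,1]$ be the limit of $(h_1-h_2)/(h_1-h_3)$. Exchanging the indices 1 and 3 if necessary, assume $\theta\ge1/2$. Fact 1 and (4) give $\min(d_2\theta,d_3)\le1$. As all degrees are at least 2, we get $d_2=2$ and $\theta=1/2$.

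Hence $2h_2-h_1-h_3$ vanishes with its gradient along the arc, and so vanishes identically. Take $h=h_1$, $h'=h_3$ and use (4). ∎

### 4.2. A single diagonal

Let $\Omega,\Omega'$ be components on the two sides of a regular arc of $\{h=h'\}$. Let $p,p'$ be their double points, and $\ell$ the $J$-line joining them. The subharmonic function
$$\psi=u_\ell-\min(h,h')$$
is nonpositive on the domain formed by $\Omega$, $\Omega'$ and the arc. It is not identically zero there, since $\min(h,h')$ is not subharmonic across the arc. Hence it is negative there.

If another neighbour of $\Omega'$ gave a different line $\ell'$ through $p'$, we would have $u_{p'}=\max(u_\ell,u_{\ell'})<\min(h,h')$ on $\Omega'$. This contradicts Fact 2. The singular points of $\{h=h'\}$ are isolated, so any two components are joined by a chain of neighbours. The same line $\ell$ therefore occurs throughout, and $\psi<0$ on $\mathbb D$.

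By (3), $f_n$ tends to $\ell$. Since $dd^cu\ne0$, the sequence is not normal, and a Brody limit lies in $\ell\setminus C$. By Picard's theorem $\ell$ is a diagonal. As $u-u_\ell\ge-\psi$, Proposition 1 is proved. ∎

### 4.3. Proof of Theorem 2

Suppose that the areas $\mathcal A_n$ of $f_n$ on $|z|<r$ exceed $n(1-\log\operatorname{dist}(f_n(0),\Delta))$. Restrict the maps to a disc of radius $r'\in(r,1)$ and rescale, so that $\Phi_{f_n}$ is integrable. Proposition 1 verifies (∗).

By Lemma 4, $(\Phi_{f_n})$ is unbounded in $L^1_{\rm loc}$. Lemma 2 thus gives a scale $\rho_n$ with nonzero limit, and $\mathcal A_n=O(\rho_n)$. By Proposition 1 and (3), $\operatorname{dist}(f_n,\Gamma)\le e^{-c\rho_n}$ on each compact set. If $\Gamma\subset C$, Lemma 1(b) bounds $\mathcal A_n$. If $\Gamma\subset\Delta$, then $\mathcal A_n\le-K\log\operatorname{dist}(f_n(0),\Delta)$. Both conclusions contradict the choice of $f_n$.

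Finally, suppose that $f_n(z_n)$ stays away from $\Delta$, with $z_n$ in a compact set. Moving $z_n$ to 0 by automorphisms, the inequality bounds the areas on compact sets. The sequence is then normal by Lemma 3(a). ∎

## 5. Entire sections are algebraic

From now on $J$ is standard and $C=A\cup B$ is as in Theorem 3.

### 5.1. Notation

Let $P,Q$ be equations of $A,B$, of degrees $a\le b$, scaled so that $|P|,|Q|\le1$ on the unit sphere of $\mathbb C^3$. For a holomorphic map $H\not\equiv0$ to $\mathbb C^3$, write $[H]$ for the induced map to $\mathbb P^2$. Multiplying a lift by a suitable unit, we can write every disc omitting $C$ as $f=[F]$, with
$$P(F)=e^{ag},\qquad Q(F)=e^{-bg}$$
for a holomorphic function $g$. Then
$$\|F\|\ge e^{|\operatorname{Re}g|},\qquad \operatorname{dist}(f,A)\asymp\Big(\frac{e^{\operatorname{Re}g}}{\|F\|}\Big)^a,\qquad \operatorname{dist}(f,B)\asymp\Big(\frac{e^{-\operatorname{Re}g}}{\|F\|}\Big)^b.\tag{5}$$
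In particular $f$ is close to $C$ exactly when $\|F\|$ is large.

For $p\in A\cap B$, let $\ell_p$ be a linear form defining the tangent to $B$ at $p$. Near $p$, the distance to this tangent is $O(\operatorname{dist}(\cdot,B)+\operatorname{dist}(\cdot,A)^2)$. Since $b\ge2$,
$$|\ell_p(F)|\le Ke^{K|\operatorname{Re}g|}/\|F\|\quad\text{when $f$ is near $p$.}\tag{6}$$
If $a\ge2$, the same bound holds for every linear form vanishing at $p$.

Put $\varpi=P^b/Q^a$, so that $\varpi\circ f=e^{2abg}$. The vector field
$$V=\nabla P\times\nabla Q$$
is homogeneous of degree $d-2$ and tangent to the curves $Y_\zeta=\{P=e^{a\zeta},\,Q=e^{-b\zeta}\}\subset\mathbb C^3$. By smoothness, transversality and Euler's identity, $V$ does not vanish over $C$. Elsewhere it vanishes exactly over the critical points of $\varpi$. Let $t_1,\dots,t_e\in\mathbb C^*$ be the critical values.

If $e^{2ab\zeta}$ is not critical, the closure of $Y_\zeta$ in $\mathbb P^3$ is a smooth complete intersection, hence is connected. It crosses the plane at infinity transversally at the $ab\ge3$ points of $A\cap B$. So the noncritical fibres of $\varpi$ in $\mathbb P^2\setminus C$ contain no entire curve.

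A *section* is a holomorphic map $F$, on a domain of $\mathbb C$, with $F(\zeta)\in Y_\zeta$. We write $\zeta=x+iy$ and $f=[F]$. Translation by $2\pi i$ preserves sections.

### 5.2. Compactness

**Lemma 5.** *Every section on $D(\zeta,1)$ satisfies $\|df(\zeta)\|\le K$.*

*Proof.* Suppose $\|df_n(\zeta_n)\|\to\infty$. By (5) and Lemma 1(b), $\operatorname{Re}\zeta_n$ is bounded. After translation, assume $\zeta_n\to\zeta_*$. A Brody limit at a point $\zeta$ lies in the fibre $\varpi=e^{2ab\zeta}$, which must be critical. Such points are isolated, so a subsequence of $f_n$ converges on a punctured disc about $\zeta_*$. Fix a small circle about $\zeta_*$.

If the limit omits $C$, then $F_n$ is bounded on the circle, hence inside it, which is a contradiction. Otherwise (5) shows that the limit is a constant $p\in A\cap B$. By (6), $\ell_p(F_n)\to0$ on the circle, hence inside it. So a Brody limit at $\zeta_*$ lies in $\{\ell_p=0\}$. If $a\ge2$, it lies in every line through $p$, which is absurd.

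If $a=1$, put $t=e^{2b\zeta_*}$. We have shown that $P^b-tQ=\ell_pP_1$, with $\deg P_1=b-1\ge2$. Also $P_1(p)\ne0$, because $dQ(p)\ne0$. The function $P_1(F_n)$ divides $e^{b\zeta}-te^{-b\zeta}$, so it has at most one zero inside the circle.

Choose a linear form $\ell$ with $\ell(p)\ne0$. On the circle, $P_1(F_n)/\ell(F_n)^{b-1}$ tends to a nonzero constant. By the argument principle, $\ell(F_n)$ has no zero inside. The maximum principle for $F_n/\ell(F_n)$ gives $f_n\to p$ inside, again a contradiction. ∎

We record three consequences.

**(C1)** A sequence of sections on discs exhausting $\mathbb C$ has a subsequence which, locally uniformly, either converges to an entire section or tends to infinity. The two cases correspond to the limit of $f_n$ omitting $C$ or lying in it.

**(C2)** Let $\zeta_0\in i\mathbb R$ and $R\ge1$. A section on $D(\zeta_0,2R)$ satisfies $\|df\|\le K/(1+|x|)$ on $D(\zeta_0,R)$. For large $|x|$, apply Lemma 1(b) on $D(\zeta,|x|/2)$.

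**(C3)** At distance at least 1 from the boundary of its domain, $f$ stays uniformly away from the zeros of $V$. Indeed $df$ is bounded, while $\log\varpi\circ f$ has derivative $2ab$. At such points, $\|V(F)\|\asymp\|F\|^{d-2}$ and $[V(F)]^*\omega\le Kf^*\omega$.

**Lemma 6.** *Entire sections are uniformly bounded on $i\mathbb R$.*

*Proof.* By (C1) and (5), there is $M_0$ such that, for entire sections, $\|F(iy)\|\ge M_0$ implies $f(x+iy)\in W$ for all $x$.

If the lemma fails, (C1) gives entire sections with norm greater than $M_0$ on longer and longer maximal intervals of $i\mathbb R$. Either one interval is unbounded, or we translate an endpoint of each to a bounded position and take a limit. In both cases we obtain an entire section with $\|F(iy)\|\ge M_0$ on a half-line, say $y>y_0$.

By Lemma 1(b), $\|df\|\le K/(y-y_0)$ on the half-plane $y>y_0$. So $\log\|F\|+K\log(y-y_0)$ is superharmonic there for large $K$. It is at least $|x|$ when $y\ge y_0+1$. This is impossible, because the Poisson integral of $|x|$ diverges. ∎

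By (C1), the set of entire sections is therefore compact.

### 5.3. Rigidity

**Lemma 7.** *Let $F\not\equiv G$ be sections on $D(\zeta,2)$ with $\|F-G\|\le\varepsilon$, where $\varepsilon$ is small enough. Then, at $\zeta$,*
$$[F-G]^*\omega\ge[V(F)]^*\omega-K\varepsilon\,dx\wedge dy.$$

*Proof.* Since $P(F)=P(G)$ and $Q(F)=Q(G)$, Taylor's formula shows that $dP$ and $dQ$, taken at $F/\|F\|$, are $O(\varepsilon)$ on the unit vector along $F-G$. By (C3) these two forms are uniformly independent on $D(\zeta,1)$. Their common kernel is spanned by $V(F)$. So $[F-G]$ is within $K\varepsilon$ of $[V(F)]$ on that disc. The latter map has bounded derivative, and Cauchy's estimates in an affine chart finish the proof. ∎

**Lemma 8.** *There are $M,\varepsilon>0$ with the following property. Let $F$ be an entire section and $G$ a section on $D(\zeta_0,2R)$, where $\zeta_0\in i\mathbb R$ and $R\ge2$. If $\|F-G\|\le\varepsilon$ on $D(\zeta_0,2R)\cap\{|x|\le M+2\}$, then*
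$$\|F(\zeta_0)-G(\zeta_0)\|\le Ke^{-R/2}.$$

*Proof.* Assume $F(\zeta_0)\ne G(\zeta_0)$. Let $m(H)$ be the mean of $\log\|H\|$ on $|\zeta-\zeta_0|=R$, and put
$$T(H)=\int\log^+\frac R{|\zeta-\zeta_0|}\,[H]^*\omega.$$
Jensen's formula gives $T(H)\le m(H)-\log\|H(\zeta_0)\|$, with equality if $H$ has no zero.

Both $\|F\|$ and $\|G\|$ are at least $e^{|x|}$, so $\|F-G\|\le2e^{-|x|}\|F\|\,\|G\|$. With Lemma 6, this gives
$$m(F-G)\le T(F)+T(G)-2R/\pi+K.\tag{7}$$

By (C3), $T(V(F))=(d-2)T(F)+O(1)$. Apply Lemma 7 where $|x|\le M$. Where $|x|>M$, the density of $[V(F)]^*\omega$ is at most $K/x^2$, by (C2) and (C3). The weight in $T$ has integral at most $2R$ on each vertical line. Hence
$$T(F-G)\ge(d-2)T(F)-KR(M\varepsilon+1/M)-K,$$
with $K$ independent of $M$ and $\varepsilon$. The same inequality holds with $T(G)$ in place of $T(F)$. Average the two and use $d-2\ge2$. Together with (7), we obtain
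$$\log\|F(\zeta_0)-G(\zeta_0)\|\le-2R/\pi+KR(M\varepsilon+1/M)+K.$$
Choose $M$ large and then $\varepsilon$ small. ∎

**Proposition 2.** *There are only finitely many entire sections. For some integer $N_0$, all of them are Laurent polynomials in $e^{\zeta/N_0}$.*

*Proof.* By (C2) and Jensen's formula, entire sections have exponential type. Suppose that two of them are $\varepsilon$-close on an upper or lower half of the strip $|x|\le M+2$. By Lemma 8, their difference decays exponentially on a half of $i\mathbb R$. But a nonzero entire function $H$ of exponential type, bounded on $i\mathbb R$, satisfies $\int\log|H(iy)|\,(1+y^2)^{-1}dy>-\infty$ [K, Ch. III]. The two sections are therefore equal.

We now argue as in the classical proof that a compact space with a positively expansive homeomorphism is finite. If there were infinitely many entire sections, compactness would give pairs $F_n\ne G_n$ with $F_n-G_n\to0$ locally uniformly. By the preceding paragraph, there is a first height $y_n>0$ at which $\max_{|x|\le M+2}\|F_n-G_n\|=\varepsilon$, and $y_n\to\infty$. Translate $iy_n$ to a bounded position by multiples of $2\pi i$ and take limits. We obtain two distinct entire sections which are $\varepsilon$-close on a lower half-strip, a contradiction.

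Translation by $2\pi i$ permutes this finite set, so its members have a common period $2\pi iN_0$. An entire function of exponential type with this period is a Laurent polynomial in $e^{\zeta/N_0}$. ∎

## 6. Discs omitting two curves

### 6.1. Notation

Let $\sigma_1,\dots,\sigma_m$ be the entire sections, and put $\sigma_0=0$. Let $\Delta$ be the union of:

- the closures of the curves $[\sigma_j](\mathbb C)$, for $j\ge1$;
- the critical fibres $\{P^b=t_kQ^a\}$;
- the lines $\{\ell_p=0\}$, for $p\in A\cap B$.

By Proposition 2, $\Delta$ is an algebraic curve. Put $\tau(\zeta)=\prod_k(e^{2ab\zeta}-t_k)$. For a disc $f=[F]$ omitting $C$ and not contained in $\Delta$, we now set
$$\Phi_f=\big|\log|\tau(g)|\big|+\sum_{j=0}^m\big|\log\|F-\sigma_j(g)\|\big|.$$

Suppose that $\rho_n\to\infty$ and that $\rho_n^{-1}\Phi_{f_n}$ is bounded in $L^1_{\rm loc}$. After extraction we have subharmonic limits
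$$w_\tau=\lim\rho_n^{-1}\log|\tau(g_n)|,\qquad w_j=\lim\rho_n^{-1}\log\|F_n-\sigma_j(g_n)\|,$$
and a harmonic limit $h=\lim\rho_n^{-1}\operatorname{Re}g_n$. Write $u=w_0$ and $\Phi=|w_\tau|+\sum|w_j|$. By (5) and Proposition 2,
$$u\ge|h|,\qquad w_j\le\max(u,K|h|),\qquad w_j=u\ \text{ a.e. on }\{u>K|h|\}.\tag{8}$$

**Proposition 3.** *If $\Phi\ne0$, then $\Phi$ dominates a positive superharmonic function. Moreover, along a subsequence, either $f_n$ converges locally uniformly or $f_n(0)$ tends to $\Delta$.*

We distinguish two cases.

### 6.2. The case $h\equiv0$

Here $w_\tau\le0$. If $w_\tau\not\equiv0$, then $-w_\tau$ is positive and superharmonic, and $\tau(g_n(0))\to0$. So $f_n(0)$ tends to the critical fibres, and we are done. Assume from now on that $w_\tau\equiv0$. The next fact is a form of the argument of [ES].

**Fact 3.** *Either $u\equiv0$, or $u$ is positive and harmonic and $\ell_p(F_n)\to0$ locally uniformly for some $p$.*

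*Proof.* With $s=e^\zeta$, the closures of the curves $Y_\zeta$ form a smooth projective family over the affine curve $S=\{s\in\mathbb C^*:s^{2ab}\ne t_k\text{ for all }k\}$. The points $p\in A\cap B$ define disjoint sections at infinity. For large $N$, the relative divisors $Np$ and $Np-p'$, with $p\ne p'$, are generated by global sections, by Riemann–Roch and because $S$ is affine. After multiplication by a power of $\tau$, the generators are polynomials in $X\in\mathbb C^3$ and $s^{\pm1}$.

Let $\nu_p=-\log\operatorname{dist}(\cdot,p)$, for the chordal distance in $\mathbb P^3$. If $\Theta$ is a tuple of generators for $Np-p'$, then on the family
$$\log\|\Theta\|=N\nu_p-\nu_{p'}+O\big(1+|\operatorname{Re}\zeta|+|\log|\tau(\zeta)||\big).$$
Indeed, $\|\Theta\|e^{\nu_{p'}-N\nu_p}$ and its inverse are semialgebraic and bounded over compact subsets of $S$, so they grow at most polynomially at the punctures. With the same error, the generators for $Np$ give $N\nu_p$, and $\log\|X\|=\sum_p\nu_p$.

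Evaluate at $(F_n,g_n)$ and divide by $\rho_n$. The errors tend to 0 in $L^1_{\rm loc}$. Thus, after extraction, $\rho_n^{-1}\nu_p(F_n)$ tends to a subharmonic function $v_p\ge0$. For $p\ne p'$ we have
$$u=\sum_pv_p,\qquad \min(v_p,v_{p'})=0,\qquad Nv_p-v_{p'}\ \text{ is subharmonic}.$$
Since $v_p=(v_p-Nv_{p'})^+$, each $v_p$ is also lower semicontinuous, hence continuous. It is harmonic where it is positive.

Suppose that $\{v_p>0\}$ is neither empty nor $\mathbb D$. Take a disc inside it which touches its boundary at a point $z_0\in\mathbb D$. All the $v_{p'}$ vanish at $z_0$. By Hopf's lemma, the mean of $v_p$ on $|z-z_0|=r$ is at least $cr$. As $Nv_{p'}-v_p$ is subharmonic, every $v_{p'}$ has mean at least $cr/N$. There are $ab\ge3$ of these functions, so this contradicts the Denjoy–Carleman–Ahlfors estimate.

Hence either $u\equiv0$, or $u=v_p$ is positive and harmonic for one $p$. In the latter case, (6) shows that every limit of $\rho_n^{-1}\log|\ell_p(F_n)|$ is at most $-u$. Hartogs' lemma concludes the proof. ∎

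If $u>0$, Proposition 3 follows from Fact 3. If $u\equiv0$, then all $w_j\le0$ by (8), and one of them is negative since $\Phi\ne0$. Then $-w_j$ is positive and superharmonic, and $F_n(0)-\sigma_j(g_n(0))\to0$. As $\|F_n\|\ge1$, the point $f_n(0)$ tends to $\Delta$.

### 6.3. The case $h\not\equiv0$

Let $E=\{h=0\}$, and let $E_0$ be the discrete set of points of $E$ where $dh=0$. Off $E$, the maps $f_n$ tend to $C$ and are normal by Lemma 1(b). Wherever they are normal, the Laplacian of $\rho_n^{-1}\log\|F_n\|$ tends locally uniformly to 0. On such a set $u$ is harmonic and the convergence to $u$ is locally uniform.

We shall show that
$$\psi=\min_{0\le j\le m}w_j-u\le0$$
is subharmonic. Off $E$, this is a version of the second main theorem for moving targets.

**Fact 4.** *The function $w=\min_jw_j$ is subharmonic off $E$.*

*Proof.* The function $w$ is upper semicontinuous. If it is not subharmonic, there is a smooth $\phi$ with $dd^c\phi<0$ such that $w-\phi$ has a finite local maximum, at some $z_0\notin E$. Choose $i$ with $w_i(z_0)=w(z_0)$, and put $k=w(z_0)/h(z_0)$. Define
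$$H_n=e^{-kg_n}(F_n-\sigma_i(g_n)),\qquad c_{j,n}=e^{-kg_n}(\sigma_j-\sigma_i)(g_n).$$
Then $\rho_n^{-1}\log\|H_n-c_{j,n}\|$ tends to $\tilde w_j=w_j-kh$, and $\tilde w_j(z_0)\ge\tilde w_i(z_0)=0$. Put $\tilde w=w-kh$.

Each $c_{j,n}$ is a fixed exponential polynomial in $g_n$, with real exponents, and $h(z_0)\ne0$. So there are $\delta>0$ and a disc about $z_0$ on which, for each $j$, either $\|c_{j,n}\|\ge e^{\delta\rho_n}$, or $c_{j,n}$ is within $e^{-\delta\rho_n}$ of a constant vector. Shrink the disc so that $\tilde w_i<\delta/2$. Indices of the first kind then satisfy $\tilde w_j\ge\delta$ and do not affect the minimum. We discard them.

Let $v$ be a limit, possibly $-\infty$, of $\rho_n^{-1}\log\|H_n'\|$. Cauchy's estimates and Hartogs' lemma give $v\le\max(\tilde w_j,-\delta)$ for each remaining $j$. Thus $v\le\max(\tilde w,-\delta)$.

If $v(z_0)=0$, the strictly subharmonic function $v+kh-\phi$ has a local maximum at $z_0$, which is impossible. If $v(z_0)<0$, then $H_n'$ is exponentially small near $z_0$, and so is the oscillation of each $H_n-c_{j,n}$. Since $\tilde w_j(z_0)\ge0$, each $\tilde w_j$ is constant near $z_0$. Then $w=kh$ near $z_0$, which again rules out the local maximum. ∎

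**Fact 5.** *Let $z_0\in E\setminus E_0$. Every subsequence has a further subsequence for which one of the following holds near $z_0$:*

*(i) $(f_n)$ is normal and $\psi=0$;*

*(ii) $\psi\le-c<0$ almost everywhere and $dd^c\psi\ge0$.*

*Proof.* Put $y_n=\operatorname{Im}g_n(z_0)$. The functions $(g_n-iy_n)/\rho_n$ converge to a local coordinate centred at $z_0$. So for some $\delta>0$, $G_n=F_n\circ g_n^{-1}$ is a section on $D(iy_n,8\delta\rho_n)$.

Let $I_n=\{iy:|y-y_n|\le4\delta\rho_n\}$. Fix $L\ge M+2$ so large that every section projects into $W$ where $|x|\ge L$. By (C1) and Proposition 2, there are $\varepsilon_n\to0$ such that, for each $\zeta\in I_n$, one of the inequalities
$$\|G_n\|\ge1/\varepsilon_n,\qquad \|G_n-\sigma_j\|\le\varepsilon_n\quad(1\le j\le m)$$
holds throughout $\overline D(\zeta,L)$. These conditions are closed in $\zeta$. They are mutually exclusive for large $n$, because the $\sigma_j$ are distinct and periodic. By connectedness, the same one holds along all of $I_n$. After extraction it does not depend on $n$.

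If it is the first one, $f_n$ maps a fixed neighbourhood of $z_0$ into $W$. So $(f_n)$ is normal and $u$ is harmonic there. Since $u\ge|h|$, we have $u(z_0)>0$, and (8) gives $\psi=0$ near $z_0$.

Otherwise apply Lemma 8 to $\sigma_j$ and $G_n$, with $R=\delta\rho_n$. It gives $\|G_n-\sigma_j\|\le Ke^{-\delta\rho_n/2}$ on the vertical diameter of $D(iy_n,2\delta\rho_n)$. On this disc, $\|G_n-\sigma_j\|\le e^{K\rho_n}$. By the two constants theorem on each half-disc,
$$\|F_n-\sigma_j(g_n)\|\le e^{-c\rho_n}$$
on a fixed neighbourhood of $z_0$.

For $k\ne j$, the limit of $\rho_n^{-1}\log\|(\sigma_j-\sigma_k)(g_n)\|$ is a multiple of $h$ on each side of $E$. Hence $w_k>w_j$ and $\psi=w_j-u\le-c$ almost everywhere near $z_0$. Finally, pull back Lemma 7 by $g_n$:
$$dd^c\log\|F_n-\sigma_j(g_n)\|\ge dd^c\log\|V(F_n)\|-O(\rho_n^2e^{-c\rho_n}).$$
By (C3), the limit gives $dd^cw_j\ge(d-2)\,dd^cu$. Thus $dd^c\psi\ge0$. ∎

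By Facts 4 and 5, $\psi$ agrees almost everywhere with a subharmonic function off $E_0$. As it is bounded above, it extends subharmonically to $\mathbb D$. It is either negative everywhere or identically zero.

*Suppose $\psi<0$.* Then $\Phi\ge-\psi$, which is positive and superharmonic. If $h(0)\ne0$, some $j\ge1$ satisfies $w_j(0)<u(0)$. Hartogs' lemma and the uniform convergence to $u$ give
$$\|F_n(0)-\sigma_j(g_n(0))\|=o(\|F_n(0)\|).\tag{9}$$
If $h(0)=0$, note that (8) and $\psi<0$ force $u\le K|h|$. Hence $\sum_jw_j\le\psi+K|h|$, and some $j\ge1$ satisfies $w_j(0)<0$. Since $\|F_n\|\ge1$, (9) holds again. In both cases $f_n(0)$ tends to $\Delta$.

*Suppose $\psi\equiv0$.* By Fact 5, $(f_n)$ is normal off $E_0$. The locally bounded function $u$ is harmonic off $E_0$, hence everywhere. It is positive, since $u\ge|h|$, and $\Phi\ge u$. If $E_0$ is empty, a subsequence of $f_n$ converges.

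Otherwise $u>0=h$ at the points of $E_0$. By (5), a subsequence tends to some $p\in A\cap B$ on a punctured neighbourhood of one of them, hence on $\mathbb D\setminus E_0$ by analytic continuation. By (6), $\ell_p(F_n)\to0$ on small circles about the points of $E_0$, and therefore inside them. So $f_n(0)$ tends to $\Delta$. This proves Proposition 3. ∎

### 6.4. Proof of Theorem 3

Let $(f_n)$ be a sequence of discs omitting $C$ which does not tend to $\Delta$ uniformly on compact sets. After extraction and composition with a convergent sequence of automorphisms, $f_n(0)$ stays away from $\Delta$.

Fix $r<1$ and consider the discs $f_n(rz)$. Their functions $\Phi_n$ are integrable, and they satisfy (∗) by Proposition 3. If $(\Phi_n)$ is bounded in $L^1_{\rm loc}$, the lifts $F_n$ are locally bounded, with $\|F_n\|\ge1$, so a subsequence of these discs converges. Otherwise Lemma 2 gives a scale with nonzero limit. Since $f_n(0)$ stays away from $\Delta$, Proposition 3 again gives a convergent subsequence.

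Letting $r\to1$ and extracting diagonally, we obtain a subsequence which converges locally uniformly on $\mathbb D$. ∎
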